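\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{Defi}{Definition}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{step}{Step}
\newcommand{\R}{\mathbb R}
\newcommand{\Hs}{\mathcal H^1}
\title{Beyond the second best Sobolev constant:\\ energy, resonances and geodesic nets in dimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $(M,g)$ be any compact Riemannian $3$-manifold. We prove that the supremum of the $\alpha$ for which $\Delta_gu+\alpha u=u^5$ has a positive solution with at most the energy of $m$ bubbles is of order $m^2$. For $m=1$ it is the second best Sobolev constant, up to normalization. As $\alpha\to\infty$, all solutions of energy $O(\sqrt\alpha)$ concentrate on stationary $1$-varifolds of finite length. We also show that $M$ has arbitrarily large resonant values, and we bound the least number of bubbles at a resonance from both sides with the optimal constant $2\log\frac{1+\sqrt5}2$.
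\end{abstract}

\noindent{\bf Keywords:} Best constants, energy function, resonant states, geodesic nets.

\noindent{\bf Mathematics Classification:} 58J05, 35B33, 53C22, 49Q20.

\section{Introduction}
\subsection{The energy function}

Let $(M,g)$ be a compact connected Riemannian $3$-manifold without boundary, and let $\Delta_g=-\mathrm{div}\nabla$. We write $S=K(3,2)^{-2}$, where $K(3,2)$ is the best Euclidean Sobolev constant. By Hebey and Vaugon \cite{hv}, there is a least number $\alpha_0=SB_0(g)$ such that
\begin{equation}\label{sob}
S\|u\|_6^2\le \int_M(|\nabla u|^2+\alpha_0u^2)\,dv_g\qquad\hbox{for all }u\in H_1^2(M).
\end{equation}
For $\alpha>0$, consider the equation
$$\Delta_gu+\alpha u=u^5,\qquad u>0.\eqno{(E_\alpha)}$$
The energy of a solution is $E(u)=\int_Mu^6dv_g$, and that of a Euclidean bubble is $E_0=S^{3/2}$. Solutions of energy at most $E_0$ exist for $\alpha<\alpha_0$ and do not exist for $\alpha>\alpha_0$. This threshold property underlies the critical functions studied by Humbert and Vaugon \cite{huv}, who point out that dimension three needs different methods.

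What happens above the threshold is described by Hebey's energy function \cite{h},
$$\mathcal E(\alpha)=\inf\{E(u):\ u\hbox{ solves }(E_\alpha)\},$$
or by the numbers
$$\beta_m=\sup\{\alpha:\ (E_\alpha)\hbox{ has a solution with }E(u)\le mE_0\}.$$
Thus $\beta_1=SB_0(g)$. The constant solution gives $\mathcal E(\alpha)\le \mathrm{Vol}(M)\alpha^{3/2}$. Druet, Hebey and Vaugon \cite{dhv} proved that $\mathcal E(\alpha)\to\infty$ on conformally flat manifolds.

Let $G_\alpha$ be the Green function of $\Delta_g+\alpha$. Its mass $R_\alpha$ is defined by
$$G_\alpha(x,y)=\frac1{4\pi d(x,y)}+R_\alpha(x)+o(1)\qquad(y\to x).$$
Druet \cite{d} showed that $\max R_{\alpha_0}=0$ if (\ref{sob}) has no extremal function. This condition has a version with several points. For distinct points $x_1,\dots,x_m$, let $\mathcal M_\alpha(x)$ be the symmetric matrix with diagonal entries $R_\alpha(x_i)$ and other entries $G_\alpha(x_i,x_j)$.

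\begin{Defi}
A configuration $x=(x_1,\dots,x_m)$ is balanced for $\alpha$ if there is $\lambda\in(0,\infty)^m$ such that $\mathcal M_\alpha(x)\lambda=0$ and $x$ is a critical point of $\langle\mathcal M_\alpha(\cdot)\lambda,\lambda\rangle$. We then call $\alpha$ resonant. The least possible $m$ is denoted by $m(\alpha)$, with $m(\alpha)=\infty$ if $\alpha$ is not resonant.
\end{Defi}

These are the conditions that govern blow-up with $m$ bubbles: see Li and Zhu \cite{lzhu} and, for Euclidean domains, \cite{kl,ms}. On the round sphere, Hebey and Wei \cite{hw} found an unbounded sequence of resonant values by placing the points regularly on a great circle.

\subsection{The problem}

We ask how $\beta_m$ grows, where the solutions of low energy are located, and whether resonances persist without symmetry. The answers involve two lengths.

\begin{Defi}
A stationary net is a nonzero finite measure $\mu=\theta\,\Hs|_\Gamma$, where $\Gamma$ is countably $1$-rectifiable with unit tangent $\tau$ and $\theta>0$, such that
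$$\int\langle\nabla_\tau X,\tau\rangle\,d\mu=0$$
for all smooth vector fields $X$. We denote by $\ell(g)$ the infimum of $\Hs(\Gamma)$ over stationary nets.
\end{Defi}

In other words, a stationary net is a stationary rectifiable $1$-varifold. Closed geodesics and balanced weighted geodesic graphs are examples. We do not require finitely many edges.

\begin{Defi}
A sweepout of length $L$ is a continuous map $\Pi:M\to\R^2$, which is a smooth submersion near some point, such that for some integer $J$ every fibre is covered by $J$ Lipschitz curves of total length at most $L$. The width $W(g)$ is the infimum of these $L$.
\end{Defi}

We shall see that $0<\ell(g)\le W(g)<\infty$, and that $\ell=W=2\pi$ on the unit sphere. We set
$$\gamma=2\log\frac{1+\sqrt5}2 .$$

\noindent{\bf Main theorem} {\it There is a universal $c_0>0$ such that the following holds on every compact connected Riemannian $3$-manifold without boundary.

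\noindent 1) We have
$$c_0\,\ell(g)\le\liminf_{\alpha\to\infty}\frac{\mathcal E(\alpha)}{\sqrt\alpha}\le \frac{E_0}\gamma\,W(g),$$
and $C^{-1}m^2\le\beta_m\le Cm^2$ for all $m\ge1$, where $C=C(M,g)$.

\noindent 2) Let $\alpha_k\to\infty$ and let $u_k$ solve $(E_{\alpha_k})$ with $E(u_k)=O(\sqrt{\alpha_k})$. Along a subsequence, $u_k^2dv_g/\|u_k\|_2^2$ converges to a stationary net $\theta\,\Hs|_\Gamma$, and $\alpha_k^{-1/2}u_k^6dv_g$ converges to a measure which is at least $c_0\Hs|_\Gamma$.

\noindent 3) There are arbitrarily large resonant values, and}
$$\frac{\ell(g)}\gamma\le\liminf_{\alpha\to\infty}\frac{m(\alpha)}{\sqrt\alpha}\le\frac{W(g)}\gamma .$$

On the unit sphere both inequalities in 3) are equalities. There, the largest resonant value with $m$ points is asymptotic to $(\gamma m/2\pi)^2$, so the configurations of Hebey and Wei are asymptotically extremal. We do not determine the optimal $c_0$. The upper bound for $\mathcal E(\alpha)$ is obtained along a sequence of $\alpha$, and we do not claim it for all large $\alpha$.

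When $M$ contains a nondegenerate simple closed geodesic, solutions concentrating on it along a sequence of $\alpha$ were constructed by Mahmoudi, Subiabre S\'anchez and Yao \cite{msy}. Part 2) is a converse to such constructions, and part 1) needs no assumption on the metric or the topology.

The upper bounds combine sums of bubbles, estimated as by Bahri and Coron \cite{bc}, with the Borsuk--Ulam argument from Gromov's waist theorem \cite{g} and a deformation in $\alpha$. For a fixed equation, related tools occur in two recent preprints: localized sharp Sobolev inequalities over families of configurations in \cite{cm}, and a degree argument with $2^k$ bubbles in \cite{ln}. For the lower bounds we pass to the limit in a stress tensor, in the spirit of Ambrosio and Soner \cite{as}. The difficulty is that $\alpha\int u^2$ can be much smaller than $\int|\nabla u|^2$. We overcome it by making the test fields conformal to second order at every bubble.

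\section{Proof of main theorem}

Throughout, $\kappa=\sqrt\alpha$ and $\psi(s)=e^{-s}/s$. The function $\psi$ is convex and decreasing, and $\psi(s)\le s|\psi'(s)|$. Since $1-e^{-\gamma}=e^{-\gamma/2}$,
\begin{equation}\label{gold}
2\sum_{j\ge1}\psi(j\gamma)=-\frac2\gamma\log(1-e^{-\gamma})=1 .
\end{equation}
We fix $r_0>0$ below the convexity radius such that $\nabla^2(d(p,\cdot)^2/2)\ge g/2$ on $B(p,r_0)$ for all $p$.

\subsection{Preliminary results}

We use three known theorems.

\begin{theorem}[Struwe \cite{st}; see \cite{dhr} for manifolds]\label{struwe}
Let $\alpha>0$ and let $(u_l)$ be bounded in $H_1^2(M)$, with $\Delta_gu_l+\alpha u_l-(u_l^+)^5\to0$ in the dual space. Along a subsequence, $\int(u_l^+)^6\to E(u)+jE_0$, where $j\ge0$ is an integer and $u$ is zero or a solution of $(E_\alpha)$.
\end{theorem}

\begin{theorem}[Li and Zhang \cite{lz}; see also \cite{lzhu}]\label{local}
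There is a universal $C$ with the following property. If a metric $\hat g$ on the ball $B_4\subset\R^3$ is close enough to the Euclidean one in $C^5$, then every positive solution of $\Delta_{\hat g}v+v=v^5$ satisfies $\int_{B_1}v^6\le C$.
\end{theorem}

\begin{theorem}[Ambrosio and Kirchheim \cite{ak}, Section 8]\label{rect}
Let $\xi$ be a vector-valued measure on $M$ whose divergence is a measure. If $\xi$ is carried by a Borel set of finite $\Hs$ measure, then $\xi=\theta\tau\,\Hs|_\Gamma$, where $\Gamma$ is countably $1$-rectifiable and $\tau$ is tangent to $\Gamma$.
\end{theorem}

\noindent{\bf The Green function.} For $t\le1$, the heat kernel equals
$$(4\pi t)^{-3/2}e^{-d^2/4t}A(t,x,y)+O(t^5)$$
in $C^1(M\times M)$. Here $A$ is smooth, is supported near the diagonal, and satisfies $A=1+O(d^2+t)$ and $\nabla A=O(d+t)$. Multiplying by $e^{-\alpha t}$ and integrating, we get for $\kappa\ge1$
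\begin{equation}\label{green}
\begin{aligned}
4\pi G_\alpha&=\kappa\psi(\kappa d)+O(e^{-\kappa d/2}+\kappa^{-4}),& 4\pi R_\alpha&=-\kappa+O(1),\\
4\pi\nabla G_\alpha&=\kappa^2\psi'(\kappa d)\nabla d+O(e^{-\kappa d/2}+\kappa^{-4}),& \nabla R_\alpha&=O(1).
\end{aligned}
\end{equation}
For $d\ge r_0$ the main terms may be dropped. For fixed $\alpha$, the function $G_\alpha-1/(4\pi d)$ is continuous on $M\times M$.

\medskip
\noindent{\bf A criterion for nets.} Both lower bounds rely on the next lemma. For the facts on densities and varifolds used in this paper, see \cite{si}.

\begin{lemma}\label{net}
Let $\mu\ne0$ and $\nu$ be finite measures on $M$. Let $T\in L^\infty(\mu)$ be a field of symmetric tensors of trace $1$, with $\int\langle T,\nabla X\rangle d\mu=0$ for all smooth $X$. Assume that, for some $c>0$, all $p$ and all small $r$,
\begin{equation}\label{decay}
\nu(\bar B(p,2r))<cr\quad\Longrightarrow\quad \mu(B(p,r/2))\le\tfrac1{100}\,\mu(B(p,2r)).
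\end{equation}
Then $\mu=\theta\,\Hs|_\Gamma$ is a stationary net, $T=\tau\otimes\tau$, and $\nu\ge\frac c4\Hs|_\Gamma$.
\end{lemma}

\noindent{\it Proof.} Let $\Gamma_0$ be the set where $\limsup_{r\to0}\nu(\bar B(p,r))/2r\ge c/4$. Then $\nu\ge\frac c4\Hs|_{\Gamma_0}$, so $\Gamma_0$ has finite length. If $p\notin\Gamma_0$, iterating (\ref{decay}) gives $\mu(B(p,r))=o(r^3)$, because $100>4^3$. Such points form a $\mu$-null set, so $\Gamma_0$ carries $\mu$.

For a smooth field $Z$, the measure $(TZ)\mu$ has divergence $\langle T,\nabla Z\rangle\mu$. We apply Theorem \ref{rect} to it, for finitely many $Z$ spanning the tangent spaces. Since $T\ne0$, we find that $\mu=\theta\,\Hs|_\Gamma$ with $\Gamma\subset\Gamma_0$ rectifiable, and that the range of $T$ is the tangent line almost everywhere. A symmetric tensor of trace $1$ with this range is $\tau\otimes\tau$. \hfill$\Box$

\medskip
\noindent{\bf Radial fields.} We shall verify (\ref{decay}) with the following fields. Let $\kappa\to\infty$, and let $P=P_\kappa\subset M$ be finite sets with $\kappa^{-1}\sum_{x\in P}\delta_x\rightharpoonup\nu$. Fix $H\ge5$ and put $c=1/(16(H+1))$.

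Suppose that $\nu(\bar B(p,2r))<cr$ with $2r<r_0$, and let $t=d(p,\cdot)$. For large $\kappa$, the ball $B(p,2r)$ contains at most $cr\kappa$ points of $P$. Consider the radii in $[r/2,r]$ at distance more than $(H+1)/\kappa$ from $t(P)$ and from the two endpoints. They form a set of measure at least $r/4$. We mollify its indicator function at scale $1/\kappa$, normalize and integrate. This gives a smooth nonincreasing $\chi$, equal to $1$ on $[0,r/2]$ and to $0$ on $[r,\infty)$, with $|\chi^{(j)}|\le C\kappa^{j-1}/r$ for $j=1,2,3$. The set $O=\{t\in\mathrm{supp}\,\chi'\}$ is at distance at least $H/\kappa$ from $P$. We put
\begin{equation}\label{radial}
X_\kappa=\chi(t)\,t\nabla t,\qquad \nabla X_\kappa=\chi(t)\nabla^2(t^2/2)+t\chi'(t)\,\nabla t\otimes\nabla t .
\end{equation}

\subsection{Proof of main theorem}

Steps 1 to 5 give the upper bounds, and Steps 6 to 9 the lower bounds.

Fix a sweepout $\Pi$ of length $L$ and a number $0<\gamma'<\gamma$. For an integer $m$, set
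$$\alpha_1=(\gamma'm/L)^2,\qquad \mathcal Z=\{x\in M^m:\ \Pi(x_1)=\dots=\Pi(x_m)\}.$$

\begin{step}\label{s1}
If $m$ is large, then $\sum_{i,j}\mathcal M_{\alpha_1}(x)_{ij}>0$ for every $x\in\mathcal Z$ with distinct entries.
\end{step}

Let $\psi_A=(\psi-\psi(A))^+$, which is convex and nonincreasing. By (\ref{gold}), we can fix $A$ and $j_0$ such that $2\sum_{j\le j_0}\psi_A(j\gamma')>1$. Let $\kappa=\gamma'm/L$. By (\ref{green}) and the positivity of the Green function, $4\pi G_{\alpha_1}\ge\kappa\psi_A(\kappa d)$ for large $m$.

Assign each $x_i$ to one of the $J$ curves covering the fibre, and order the points along each curve. At least $m-Jj$ pairs are $j$ places apart on the same curve, and their distances add up to at most $jL$. Jensen's inequality gives
$$\frac{4\pi}{m\kappa}\sum_{i,j}\mathcal M_{\alpha_1}(x)_{ij}\ge-1-o(1)+2\sum_{j\le j_0}\frac{m-Jj}m\,\psi_A\Big(\frac{j\gamma'm}{m-Jj}\Big).$$
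The right side is positive for large $m$. This proves Step \ref{s1}.

\medskip
Until the end of Step \ref{s5}, we fix a large $m$ which is a power of $2$.

\begin{step}\label{s2}
Some configuration of $m$ points is balanced for some $\alpha\ge\alpha_1$.
\end{step}

Take a chart $z=(z_1,z_2,z_3)$ around $0$ in which $\Pi=(z_1,z_2)$ up to a constant. Identify $\{1,\dots,m\}$ with the leaves of a complete binary tree. To each of its $m-1$ inner vertices $a$, of depth $|a|$, attach a unit vector $\omega_a\in S^2$. For a small fixed $b>0$, put
$$y_i=\sum_{a\ \mathrm{ancestor\ of}\ i}\pm\, b^{|a|+1}\omega_a ,$$
where the sign tells which child of $a$ leads to $i$. These configurations have distinct entries and form a manifold $Y\simeq(S^2)^{m-1}$. The automorphism group $\mathcal G$ of the tree, of order $2^{m-1}$, acts freely on $Y$ by permuting the entries.

For $x\in M^m$, let
$$\Pi_0(x)=\Big(\Pi(x_i)-\frac1m\sum_j\Pi(x_j)\Big)_{1\le i\le m}.$$
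This equivariant map takes values in a space of dimension $2(m-1)$, and its zero set is $\mathcal Z$. On $Y$ it is an invertible linear function of the first two components of the $\omega_a$. Its zeros there are given by $\omega_a=\pm e_3$. They are nondegenerate and form a single orbit. By invariance of the number of zeros modulo $2$ of a section over $Y/\mathcal G$, every equivariant deformation of $Y$ meets $\mathcal Z$. This is the argument of \cite{g}.

Now let $x$ have distinct entries. The largest eigenvalue of $\mathcal M_\alpha(x)$ is simple and has a positive unit eigenvector $\lambda$. Its derivative in $\alpha$ is
$$-\int_M\Big(\sum_i\lambda_iG_\alpha(x_i,\cdot)\Big)^2dv_g<0.$$
It tends to $+\infty$ as $\alpha\to0$ and to $-\infty$ as $\alpha\to\infty$. So it vanishes at a unique $\alpha=\Lambda(x)$. The function $\Lambda$ is smooth and symmetric, and it tends to $\infty$ when two points collide. Its critical points are balanced configurations. By Step \ref{s1}, $\Lambda>\alpha_1$ on $\mathcal Z$.

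If $\Lambda$ had no critical value in $[\alpha_1,\infty)$, its negative gradient flow would push $Y$ into $\{\Lambda<\alpha_1\}$, and so off $\mathcal Z$. This is impossible, which proves Step \ref{s2}.

\medskip
We turn to solutions. Set
$$\Sigma=\{u\in H_1^2(M):\|u^+\|_6=1\},\qquad Q_\alpha(u)=\int_M(|\nabla u|^2+\alpha u^2)\,dv_g .$$
For small $\varepsilon>0$ and $p\in M$, define
$$B_p=\frac{(3\varepsilon^2)^{1/4}}{(\varepsilon^2+d(p,\cdot)^2)^{1/2}},\qquad w_p=B_p^5\,\mathbf 1_{B(p,\sqrt\varepsilon)},\qquad U_p=(\Delta_g+\alpha_1)^{-1}w_p .$$
Let $\mathcal T=\{t\in[0,1]^m:\sum t_i=1\}$. For $(t,x)\in\mathcal T\times M^m$, let $F(t,x)\in\Sigma$ be the normalization of $U=\sum t_iU_{x_i}$. The map $F$ is continuous and invariant under permutations. We call $(t,x)$ degenerate if some $t_i$ vanishes or two of the $x_i$ coincide.

\begin{step}\label{s3}
For fixed $\alpha$, uniformly as $\varepsilon\to0$, we have $Q_\alpha(F)\le m^{2/3}S+o(1)$ everywhere and $Q_\alpha(F)\le(m-1)^{2/3}S+o(1)$ at degenerate points. For small $\varepsilon$, we have $Q_{\alpha_1}(F)<m^{2/3}S$ on $\mathcal T\times\mathcal Z$.
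\end{step}

On $\R^3$, the bubble satisfies $\Delta B=B^5$, $\int B^6=E_0$ and $\int B^5=q$, where $q=4\pi(3\varepsilon^2)^{1/4}$. In normal coordinates at $p$, the volume element and the ratio $d(z,z')/|z-z'|$ are $1+O(|z|^2+|z'|^2)$. Also $\int|z|^2B^6=O(\varepsilon^2)$ and $\int_{|z|>\sqrt\varepsilon}B^6=O(\varepsilon^{3/2})$. It follows that $U_p\le CB_p$ on $M$, that $U_p=(1+o(1))B_p$ on $B(p,\sqrt\varepsilon)$, and that
\begin{equation}\label{one}
\int w_p^{6/5}=E_0+o(\varepsilon),\qquad \int w_pU_p=E_0+q^2R_{\alpha_1}(p)+o(\varepsilon).
\end{equation}

Let $w=\sum t_iw_{x_i}$, so that $Q_{\alpha_1}(U)=\int wU$. H\"older's inequality gives two bounds:
\begin{equation}\label{two}
Q_{\alpha_1}(F)\le\|w/U\|_{3/2},\qquad Q_{\alpha_1}(F)\le\frac{\|w\|_{6/5}^2}{\int wU}.
\end{equation}
As $w/U\le\max_{t_i>0}w_{x_i}/U_{x_i}$, the first one yields
\begin{equation}\label{max}
Q_{\alpha_1}(F)^{3/2}\le(1+o(1))\int\max_{t_i>0}w_{x_i}^{6/5}.
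\end{equation}
Since $\|F\|_2\to0$, the first two claims follow.

Suppose that the third claim fails along a sequence $\varepsilon\to0$, at points $(t,x)\in\mathcal T\times\mathcal Z$ which we may assume to converge. Put $d_{ij}=d(x_i,x_j)$. By (\ref{max}), $d_{ij}/\varepsilon\to\infty$ for $i\ne j$. Let $\sigma=\varepsilon\sum_{i<j}d_{ij}^{-1}$, so that $\varepsilon=O(\sigma)$ and $\sigma\to0$. Direct integration gives
$$\int\max(B_{x_i},B_{x_j})\min(B_{x_i},B_{x_j})^5=O\big((\varepsilon/d_{ij})^3\big)=o(\sigma).$$
Restricting both integrations to balls of radius a large multiple of $\varepsilon$, we also get $\int w_{x_i}U_{x_j}\ge(1-o(1))q^2G_{\alpha_1}(x_i,x_j)$. Together with (\ref{one}), these estimates show that
\begin{align*}
\int w^{6/5}&\le E_0\sum t_i^{6/5}+o(\sigma),\\
\int wU&\ge E_0\sum t_i^2+q^2\langle\mathcal M_{\alpha_1}(x)t,t\rangle-o(\sigma).
\end{align*}

We have $(\sum t_i^{6/5})^{5/3}\le m^{2/3}\sum t_i^2$, with equality only for equal weights. So (\ref{two}) forces $t_i\to1/m$. Then $q^2\langle\mathcal M_{\alpha_1}(x)t,t\rangle\ge c'\sigma$ for some $c'>0$. Indeed, this follows from Step \ref{s1} if the limit points are distinct, and from the pole of the Green function otherwise. Now (\ref{two}) gives $Q_{\alpha_1}(F)<m^{2/3}S$, a contradiction. This proves Step \ref{s3}.

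\medskip
In the chart of Step \ref{s2}, choose $r$ so that the closed coordinate balls of radius $2r$ around the $y_i$ are disjoint for all $y\in Y$. Let $\chi_i(z)=\chi_*(z-y_i)$, where the cut-off $0\le\chi_*\le1$ equals $1$ for $|z|\le r$ and $0$ for $|z|\ge2r$. We choose it so that $\chi_0=(1-\sum_{i\ge1}\chi_i^2)^{1/2}$ is smooth. For a probability measure $\rho$ on $M$ and $1\le i\le m$, put
$$a_i=\int\chi_i^6\,d\rho,\qquad b_i=\int\chi_i^6\,(z-y_i)\,d\rho,\qquad e=\int\min\Big(1,\min_i\frac{|z-y_i|}r\Big)d\rho .$$
The last integrand is $1$ outside the chart. Fix $e_0>0$ with $3(me_0)^{2/3}\le1/2$. We say that $\rho$ is centred at $y$ if $e\le e_0$, all the $a_i$ are equal, and all the $b_i$ vanish. A function $u\in\Sigma$ is centred if $(u^+)^6dv_g$ is centred at some $y\in Y$.

\begin{step}\label{s4}
There are $\alpha_2>\alpha_1$ and $c_+\in(m^{2/3}S,(m+1)^{2/3}S)$ with the following property. Every centred $u\in\Sigma$ satisfies $Q_{\alpha_2}(u)\ge m^{2/3}S$, and $Q_{\alpha_2}(u)>c_+$ if moreover $e=e_0$.
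\end{step}

We may replace $u$ by $u^+$. Let $s=1-\sum a_i$. We have $1-\sum_{i\ge1}\chi_i^6\le3\chi_0^2$, and the integral of $u^6$ over $\{\chi_0\ne0\}$ is at most $e_0$. By H\"older's inequality, $s\le3e_0^{2/3}\|\chi_0u\|_6^2$.

Let $\alpha\ge\alpha_0+\sup\sum_{i\ge0}|\nabla\chi_i|^2$. Applying (\ref{sob}) to each $\chi_iu$, we get
\begin{align*}
Q_\alpha(u)&\ge\sum_{i=0}^mQ_{\alpha_0}(\chi_iu)\ge S\big(m^{2/3}(1-s)^{1/3}+\|\chi_0u\|_6^2\big)\\
&\ge S\big(m^{2/3}+\tfrac12\|\chi_0u\|_6^2\big).
\end{align*}
This is the first claim.

If the second claim failed, there would be $\alpha_l\to\infty$ and centred functions $u_l$ with $e=e_0$ and $Q_{\alpha_l}(u_l)\to m^{2/3}S$. Then $\|u_l\|_2\to0$. By the inequalities above, $a_i\to1/m$, and $\chi_iu_l$ is asymptotically extremal in (\ref{sob}) for each $i\ge1$. By the concentration-compactness lemma \cite{l}, $(\chi_iu_l)^6$ concentrates at one point along a subsequence. Since $b_i=0$, this point is the limit of $y_i$. Hence $e\to0$, a contradiction. This proves Step \ref{s4}.

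\begin{step}\label{s5}
For some $\alpha\in[\alpha_1,\alpha_2]$, equation $(E_\alpha)$ has a solution of energy less than $(m+1)E_0$.
\end{step}

Let $\rho(t,x)$ be a continuous family of probability measures, invariant under permutations. On $\mathcal T\times M^m\times Y$, consider the system
\begin{equation}\label{syst}
\Pi_0(x)=0,\qquad a_1=\dots=a_m,\qquad b_1=\dots=b_m=0,\qquad e\le e_0 .
\end{equation}
It has $6m-3$ equations and as many unknowns. It is equivariant under the product of the symmetric group, acting on $(t,x)$, and of $\mathcal G$, acting on $y$. This action is free where $(t,x)$ is not degenerate. Call $\rho$ admissible if no solution is degenerate or has $e=e_0$. The orbits of solutions then have a degree modulo $2$, which is invariant under admissible homotopies.

Take first $\rho_0=\sum t_i^6\delta_{x_i}/\sum t_i^6$. If $\rho_0$ is centred at $y$, each of the $m$ balls contains exactly one atom. Hence $x$ is a permutation of $y$, the weights are equal, and $e=0$. Near such a point, after relabelling, the equations on $a_i$ and $b_i$ say that $t_i=1/m$ and $x_i=y_i$, and they are nondegenerate in $(t,x)$. What remains is the equation $\Pi_0(y)=0$ of Step \ref{s2}. Thus $\rho_0$ is admissible and has degree $1$.

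For small $\varepsilon$, the linear homotopy from $\rho_0$ to $F^6dv_g$ is admissible. Indeed, consider a convergent sequence of solutions along it, with $\varepsilon\to0$. In the limit each closed ball contains some $x_j$ with $t_j>0$, so the limit is not degenerate. Then $F^6dv_g-\rho_0\rightharpoonup0$, and so $e\to0$.

By Step \ref{s3}, we can fix such an $\varepsilon$ and a level $c_-\in((m-1)^{2/3}S,m^{2/3}S)$ for which
\begin{equation}\label{levels}
\begin{gathered}
Q_{\alpha_2}(F)\le c_+\ \hbox{everywhere},\qquad Q_{\alpha_2}(F)\le c_-\ \hbox{at degenerate points},\\
Q_{\alpha_1}(F)\le c_-\ \hbox{on }\mathcal T\times\mathcal Z .
\end{gathered}
\end{equation}

Assume now that the step is false. The numbers $c_\pm^{3/2}$ are less than $(m+1)E_0$ and are not multiples of $E_0$. We claim that the gradient $\nabla Q_\alpha$ on $\Sigma$ is bounded away from zero when $Q_\alpha$ is close to $c_\pm$, uniformly in $\alpha\in[\alpha_1,\alpha_2]$. Otherwise Theorem \ref{struwe}, applied to $c_\pm^{1/4}u_l$ for an almost critical sequence $u_l$, would produce a solution of energy less than $(m+1)E_0$.

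Let $h\ge0$ be a cut-off supported near $c_\pm$, with $h(c_\pm)=1$, and let $A>c_+/\alpha_1$. The equation
$$\frac{du}{d\alpha}=-A\,h(Q_\alpha(u))\frac{\nabla Q_\alpha(u)}{\|\nabla Q_\alpha(u)\|^2}$$
has a bounded, locally Lipschitz right side. Let $\Phi_s:\Sigma\to\Sigma$ be its flow from $\alpha=s$ to $\alpha=\alpha_2$. Whenever $Q_\alpha(u)=c_\pm$, we have $\frac d{d\alpha}Q_\alpha(u)=\int u^2-A<0$. Hence $\Phi_s$ maps $\{Q_s\le c_\pm\}$ into $\{Q_{\alpha_2}\le c_\pm\}$.

By (\ref{levels}) and Step \ref{s4}, the measures $((\Phi_sF)^+)^6dv_g$, for $s\in[\alpha_1,\alpha_2]$, form an admissible homotopy. At $s=\alpha_2$ the degree is $1$. At $s=\alpha_1$, a solution of (\ref{syst}) has $x\in\mathcal Z$, and so $Q_{\alpha_2}(\Phi_{\alpha_1}F)\le c_-<m^{2/3}S$. Step \ref{s4} excludes this, so the degree is $0$. This contradiction proves Step \ref{s5}.

\medskip
We come to the lower bounds. Let $u$ solve $(E_\alpha)$ with $\alpha$ large. Put $\hat g=\alpha g$ and $v=\alpha^{-1/4}u$. Then
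$$\Delta_{\hat g}v+v=v^5,\qquad \int v^6dv_{\hat g}=E(u).$$
On balls of bounded radius, $\hat g$ is as close to the Euclidean metric as we wish. In the next step everything refers to $\hat g$, and all constants are universal.

By small-energy regularity, there is $\varepsilon_0>0$ such that $v(x)^4\le1/(2r^2)$ whenever $r\le1$ and $\int_{B(x,r)}v^6\le\varepsilon_0$. Let $r(x)$ be the largest $r\le1$ satisfying this integral bound. Among the balls $B(x,r(x))$ with $r(x)<1$, select disjoint ones greedily, each time with at most twice the least available radius. Each selected ball carries energy $\varepsilon_0$. Let $P$ be the set of their centres. Then $d(x,P)\le3r(x)$ whenever $r(x)<1$. With $\delta=\min(1,d(\cdot,P))$, we obtain
\begin{equation}\label{point}
v^4\le5\delta^{-2}\ \hbox{ on }M,\qquad v^4\le\tfrac12\ \hbox{ where }d(\cdot,P)\ge3 .
\end{equation}
By Theorem \ref{local}, a ball of radius $2$ contains a bounded number of points of $P$.

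For a vector field $X$, let $\phi_X=\frac13\mathrm{div}X$, and let $DX$ be the trace-free symmetric part of the endomorphism $\nabla X$. Both are the same for $g$ and $\hat g$.

\begin{step}\label{s6}
Let $\zeta>0$ be Lipschitz with $|\nabla\zeta|\le\zeta$. If $X$ is smooth and $\sum_{j\le2}|\nabla^jDX|\le\zeta^2$, then
$$\Big|\int\big(\phi_X-\tfrac14\Delta\phi_X\big)v^2\Big|\le C\int\zeta^2v^2 .$$
\end{step}

Multiplying the equation by $Xv+\frac12\phi_Xv$ gives the Pohozaev identity
\begin{equation}\label{poho}
\int\big(\phi_X-\tfrac14\Delta\phi_X\big)v^2=\int DX(\nabla v,\nabla v).
\end{equation}
Multiplying it by $\delta^2\zeta^2v$ and using (\ref{point}) gives
\begin{equation}\label{cacc}
\int\delta^2\zeta^2|\nabla v|^2\le C\int\zeta^2v^2 .
\end{equation}
It is therefore enough to find $X'$ such that $\sum_{j\le3}|\nabla^j(X'-X)|\le C\zeta^2$, and such that $DX'$ and $\nabla DX'$ vanish on $P$. Indeed, we then have $|DX'|\le C\delta^2\zeta^2$, and we apply (\ref{poho}) to $X'$ and use (\ref{cacc}).

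Split $P$ into a bounded number of classes, in each of which the mutual distances exceed $2$. We correct the field one class at a time. Suppose that the tensor $h=DX$ of the current field satisfies $\sum_{j\le2}|\nabla^jh|\le C\zeta^2$, and that $h$ and $\nabla h$ vanish on the earlier classes. Let $x$ be in the next class, and let $s$ be the minimum of $1$ and the distance from $x$ to the earlier classes. By Taylor's formula,
$$|h(x)|\le C\zeta(x)^2s^2,\qquad|\nabla h(x)|\le C\zeta(x)^2s .$$
In normal coordinates at $x$, write $h_{ij}=h_{ij}(x)$ and $h_{ijk}=\nabla_kh_{ij}(x)$. The field
$$Z_i=h_{ij}z_j+\tfrac12(h_{ijk}+h_{ikj}-h_{jki})z_jz_k$$
satisfies $DZ=h$ and $\nabla DZ=\nabla h$ at $x$. We subtract from the current field the product of $Z$ with a standard cut-off supported in $B(x,s/2)$. This correction has $C^3$ norm at most $C\zeta(x)^2$, whatever the value of $s$. The corrections within a class have disjoint supports and vanish near the earlier classes. As the number of classes is bounded, Step \ref{s6} follows.

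\begin{step}\label{s7}
Part 2) of the main theorem holds.
\end{step}

We drop the index $k$. Since $\varepsilon_0\#P\le E(u)=O(\kappa)$, we may assume that
$$\frac{u^2dv_g}{\|u\|_2^2}\rightharpoonup\mu,\qquad\frac1\kappa\sum_{x\in P}\delta_x\rightharpoonup\nu,$$
and that $\kappa^{-1}u^6dv_g$ converges. The last limit is at least $\varepsilon_0\nu$.

Let $X$ be a fixed smooth field. The $\hat g$-derivatives of $DX$ and $\phi_X$ tend to zero. We apply Step \ref{s6} with $\zeta^2=|DX|+\eta$, let $\kappa\to\infty$, and then let $\eta\to0$. This gives
$$\Big|\int\phi_X\,d\mu\Big|\le C\int|DX|\,d\mu .$$
By the Hahn--Banach theorem, there is a trace-free symmetric $T_0\in L^\infty(\mu)$ with $\int(\phi_X+\langle T_0,DX\rangle)d\mu=0$ for all $X$. So $T=\frac13g+T_0$ is as in Lemma \ref{net}.

It remains to check (\ref{decay}). Let $X_\kappa$ and $O$ be as in (\ref{radial}), and let $\hat d$ be the $\hat g$-distance. Put
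$$\omega=e^{-\hat d(\cdot,O)/2},\qquad \omega_1=e^{-\hat d(\cdot,B_g(p,r))/2}\ge\omega .$$
For small $r$ and large $\kappa$, Step \ref{s6} applies to $X_\kappa$ with $\zeta^2=r\omega_1^2+C\omega^2$. Moreover $\phi_{X_\kappa}-\frac14\Delta_{\hat g}\phi_{X_\kappa}\ge\frac12\chi(t)-C\mathbf 1_O$. Hence
\begin{equation}\label{ball}
\int_{B_g(p,r/2)}v^2\le Cr\int\omega_1v^2+C\int\omega^2v^2 .
\end{equation}

Let $\eta$ be a cut-off equal to $0$ where $\hat d(\cdot,P)\le3$ and to $1$ where $\hat d(\cdot,P)\ge4$. Multiplying the equation by $\eta^2\omega^2v$ and using (\ref{point}), we get $\frac12\int\eta^2\omega^2v^2\le\int|\nabla(\eta\omega)|^2v^2$. Since $|\nabla\omega|\le\omega/2$ and $\hat d(O,P)\ge H$, it follows that
$$\int\omega^2v^2\le C\int_{\hat d(\cdot,P)\le4}\omega^2v^2\le Ce^{-H/2}\int\omega_1v^2 .$$
We insert this in (\ref{ball}) and pass to the limit:
$$\mu(B(p,r/2))\le C(r+e^{-H/2})\,\mu(\bar B(p,r)).$$
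For a large universal $H$, this is (\ref{decay}). Lemma \ref{net} now proves Step \ref{s7}, with $c_0=\varepsilon_0c/4$.

\medskip
We next consider a sequence of configurations $x=(x_1,\dots,x_m)$, balanced for $\alpha\to\infty$, with $m=O(\kappa)$. We normalize $\sum\lambda_i^2=1$, and we may assume that
$$\frac1\kappa\sum\delta_{x_i}\rightharpoonup\nu,\qquad\sum\lambda_i^2\delta_{x_i}\rightharpoonup\mu' .$$
Put $d_{ij}=d(x_i,x_j)$ and $s_{ij}=\kappa d_{ij}$. Sums over pairs are restricted to $d_{ij}<r_0$. Let $V_\kappa$ be the varifold formed by the geodesic segments $[x_i,x_j]$, $i<j$, with multiplicities $\kappa\lambda_i\lambda_j|\psi'(s_{ij})|$. Such a segment has mass
$$w_{ij}=\lambda_i\lambda_js_{ij}|\psi'(s_{ij})| .$$

\begin{step}\label{s8}
Along a subsequence, $V_\kappa$ converges as a varifold to a stationary net $\mu=\theta\,\Hs|_\Gamma$.
\end{step}

The matrix $\mathcal M_\alpha(x)$ has positive off-diagonal entries and a positive null vector, so it is negative semidefinite. Hence $G_\alpha(x_i,x_j)\le\max|R_\alpha|$, and (\ref{green}) gives $s_{ij}\ge1/2$ for large $\kappa$. Consequently $\sum_je^{-s_{ij}/4}\le C$ for every $i$.

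This bound controls the errors when (\ref{green}) is inserted into the two balance conditions. Let $\eta$ be a fixed Lipschitz function and $\eta_i=\eta(x_i)$. We multiply the $i$-th row of $\mathcal M_\alpha(x)\lambda=0$ by $\eta_i^2\lambda_i$, sum, and use $\eta_i^2+\eta_j^2-2\eta_i\eta_j=O(s_{ij}^2/\kappa^2)$. This gives
\begin{equation}\label{b1}
\sum_{i<j}\eta_i\eta_j\lambda_i\lambda_j\psi(s_{ij})=\frac12\sum_i\eta_i^2\lambda_i^2+o(1).
\end{equation}
Next, move the points with arbitrary velocities $X_i$, and let $\dot d_{ij}$ be the derivative of $d_{ij}$. Criticality gives
\begin{equation}\label{b2}
\kappa\sum_{i<j}\lambda_i\lambda_j|\psi'(s_{ij})|\,\dot d_{ij}=O\big(\kappa^{-1}\max|X_i|\big).
\end{equation}
If $X_i=X(x_i)$, the left side is the first variation of $V_\kappa$ along $X$.

The masses of the $V_\kappa$ are bounded, so a subsequence converges to a stationary varifold $V$. Let $\mu$ be its weight. By (\ref{b1}) and $\psi\le s|\psi'|$, we have $\mu\ge\mu'/2$, and in particular $\mu\ne0$.

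We apply (\ref{b2}) to the field (\ref{radial}). Its divergence along any line is at least $\frac12\chi(t)-C\mathbf 1_O$. A segment which meets $O$ has $s_{ij}\ge H$. Since $2\lambda_i\lambda_j\le\lambda_i^2+\lambda_j^2$, such segments have total mass at most $Ce^{-H/2}\mu'(B(p,2r))+o(1)$. Thus (\ref{decay}) holds for large $H$.

We can now use Lemma \ref{net}, taking for $T(p)$ the mean of $e\otimes e$ over the unit directions $e$ of $V$ at $p$. The equality $T=\tau\otimes\tau$ means that $\pm\tau$ is the only direction. This proves Step \ref{s8}.

\begin{step}\label{s9}
We have $\nu\ge\gamma^{-1}\Hs|_\Gamma$.
\end{step}

At $\Hs$-almost every $p\in\Gamma$, the blow-ups of $V$ converge to the line $\R\tau(p)$ with multiplicity $\theta(p)$. Fix such a point. Let $f$ be the signed distance to a small surface through $p$ orthogonal to $\tau(p)$. Let $\eta_0$ be smooth, even, nonincreasing on $[0,\infty)$ and supported in $(-1,1)$, with $\eta_0=1$ near $0$. For small $r$, put $\eta=\eta_0(d(p,\cdot)/r)$.

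Number the points in $B(p,2r)$ so that $f(x_i)$ is nondecreasing. The other points contribute $o(1)$ below. Let $n_i$ be the number of $j\le i$ with $x_j\in B(p,r)$, and let $N=\max n_i/\kappa$. Then $\limsup N\le\nu(\bar B(p,r))$. We use (\ref{b2}) with
$$X_i=\kappa^{-1}n_i\,\eta_i^2\,\nabla f(x_i).$$
For $i<j$, put $c_{ij}=(f(x_j)-f(x_i))/d_{ij}\in[0,1]$. Then
$$\kappa\,\dot d_{ij}=c_{ij}(\eta_j^2n_j-\eta_i^2n_i)+O(Ns_{ij}),$$
and $\dot d_{ij}=0$ unless one of the two points is in $B(p,r)$. Moreover
\begin{align*}
\eta_j^2n_j-\eta_i^2n_i&=\eta_i\eta_j(n_j-n_i)+(\eta_j-\eta_i)(\eta_jn_j+\eta_in_i)\\
&\ge\eta_i\eta_j(n_j-n_i)-\kappa N(\eta_i^2-\eta_j^2)^+ .
\end{align*}
Set
$$I=\sum_{i<j}\eta_i\eta_j\lambda_i\lambda_j\,c_{ij}|\psi'(s_{ij})|(n_j-n_i).$$
By (\ref{b2}) and Step \ref{s8},
\begin{equation}\label{up}
\limsup I\le\nu(\bar B(p,r))\Big(\int\big(-\partial_\tau f\,\partial_\tau(\eta^2)\big)^+d\mu+C\mu(\bar B(p,r))\Big).
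\end{equation}

To bound $I$ from below, note that $|\psi'(s)|(s'-s)\ge\psi(s)-\psi(s')$ by convexity. Since $\psi\le s|\psi'|$, we deduce that for $0\le c\le1$ and $s,s'>0$,
$$c\,|\psi'(s)|\,s'\ge(2c-1)\,s|\psi'(s)|+\psi(s)-\psi(s').$$
We apply this with $c=c_{ij}$, $s=s_{ij}$ and $s'=\gamma(n_j-n_i)$, for the pairs with $\eta_i\eta_j\ne0$. The $n_i$ are distinct integers on $B(p,r)$. So the Cauchy--Schwarz inequality and (\ref{gold}) give
$$\sum_{i<j}\eta_i\eta_j\lambda_i\lambda_j\,\psi(\gamma(n_j-n_i))\le\frac12\sum_i\eta_i^2\lambda_i^2 .$$
In view of (\ref{b1}), the terms $\psi(s)-\psi(s')$ contribute at least $-o(1)$ in total. Hence
\begin{equation}\label{down}
\gamma\liminf I\ge\lim\sum_{i<j}\eta_i\eta_j(2c_{ij}-1)w_{ij}=\int\eta^2\big(2|\partial_\tau f|-1\big)d\mu .
\end{equation}

Now let $r\to0$. The bracket in (\ref{up}) tends to $\theta(p)$, and the right side of (\ref{down}) equals $r\theta(p)\int_\R\eta_0^2+o(r)$. As $\int_\R\eta_0^2$ can be taken close to $2$, we get
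$$\liminf_{r\to0}\frac{\nu(\bar B(p,r))}{2r}\ge\frac1\gamma .$$
This proves Step \ref{s9}.

\begin{step}
Conclusion
\end{step}

First, $W(g)<\infty$. Indeed, triangulate $M$ smoothly, send the vertices to points of $\R^2$ in general position, and extend linearly. Each fibre then meets each simplex in at most a segment.

Next, $\ell(g)\ge r_0$. Indeed, let $p$ be in the support of a stationary net, and test stationarity with the fields $\chi(t)t\nabla t$. By the coarea formula, $\Gamma$ meets $\partial B(p,t)$ for almost every $t<r_0$.

Steps \ref{s2} and \ref{s5} hold for every large power $m$ of $2$. Letting $m\to\infty$, and then $L\to W(g)$ and $\gamma'\to\gamma$, we obtain the upper bounds in 1) and 3). Step \ref{s5} also gives $\beta_{m+1}\ge(\gamma'm/L)^2$ for these $m$. Since $\beta_m$ is positive and nondecreasing, $\beta_m\ge C^{-1}m^2$ for all $m$.

Step \ref{s7} is part 2). It implies the lower bound in 1), and hence $\beta_m\le Cm^2$. Step \ref{s9} gives $\lim m/\kappa=\nu(M)\ge\ell(g)/\gamma$, which is the lower bound in 3). This completes the proof of the main theorem, and 3) shows that $\ell(g)\le W(g)$.

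We finally check the statements on the unit sphere $S^3\subset\R^4$. A linear projection onto $\R^2$ shows that $W\le2\pi$. Let $\theta\,\Hs|_\Gamma$ be a stationary net of finite length. Almost every equator meets $\Gamma$ transversally in a finite set. By slicing, the first variation of the net in either hemisphere is the sum of the weighted conormals at these points. The set is not empty, as one sees by testing with the gradient of the height function. It is not a single point, as one sees by testing with Killing fields. Crofton's formula gives $\Hs(\Gamma)\ge2\pi$, and so $\ell=W=2\pi$.

By symmetry, a regular $m$-gon on a great circle is a critical point of the function $\Lambda$ of Step \ref{s2}, for every $m$. Step \ref{s1} bounds its resonant value from below, and part 3) bounds all resonant values with $m$ points from above. Both bounds are $(1+o(1))(\gamma m/2\pi)^2$.

\end{document}
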